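\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}
\title[Ulam's method for Anosov maps]{Convergence of Ulam's Method for Nonlinear Anosov Maps of the Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ulam's method, on the standard square grids and without added smoothing, converges to the SRB measure of every smooth Anosov diffeomorphism of the two-torus whose SRB measure is not the measure of maximal entropy. This condition is open and dense, and it can be verified on a single periodic orbit. The convergence is locally uniform in the map. In particular, difference quotients of the stationary vectors of Ulam matrices converge to the linear response when the increment decreases slowly enough. The proof combines the roughness of the stable foliation with Hochman's inverse theorem for entropy.
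\end{abstract}

\maketitle

\section{Introduction}
A basic problem in the study of chaotic systems is to recover the Sinai-Ruelle-Bowen (SRB) measure of a map, and its reaction to a perturbation, from a finite matrix. The best known recipe is due to Ulam \cite{U}. One cuts the phase space into small cells, records the proportion of each cell that is sent into each other cell, and takes the stationary vector of the resulting stochastic matrix. Ulam's conjecture, in the form stated in \cite{BK}, is that these vectors converge weakly to the SRB measure as the cells shrink. It holds for large classes of piecewise expanding maps \cite{BK, Li}, where it also leads to computations with certified errors \cite{GN}, and it fails for some interval maps \cite{Bl}. For expanding circle maps, Bahsoun, Galatolo, Nisoli and Niu \cite{BGNN} showed that smoother versions of the scheme compute the linear response as well, and they left the implementation for hyperbolic systems open. See \cite{GLN} for recent work on Ulam's method and the response of nonautonomous systems.

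\bigskip

For Anosov maps, convergence is known for modifications of the method. One can replace the grid by Markov partitions \cite{Fro}, add noise and remove it after the mesh has gone to zero \cite{DJ}, add noise on a scale much larger than the mesh \cite{BKL}, or work with Fourier modes \cite{CF}. For maps with contracting fibres one can exploit the skew product structure \cite{GN0}. Blank, Keller and Liverani \cite{BKL} showed that the unmodified Ulam matrices may have spurious eigenvalues, and listed the unmodified scheme among their open questions. To our knowledge, the published results do not decide whether it converges for a given Anosov map, apart from special cases such as maps preserving Lebesgue measure.

\bigskip

In this paper we prove convergence for every smooth Anosov diffeomorphism of $\TT^2$ outside an explicit closed and nowhere dense set. It is enough that one periodic orbit have an unstable Lyapunov exponent different from the topological entropy. The matrices are the original ones of Ulam, the limit is taken over all grid sizes, and neither the map nor the grid is randomized.

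\bigskip

There are two obstacles. First, the noise introduced by the scheme is discontinuous on the scale of its own amplitude, so that the usual results on stochastic stability \cite{Ki} do not apply. Second, this noise depends on the position of the orbit relative to the grid, and we have no information on how these positions are distributed. We therefore allow them to be arbitrary, and show that a lattice cannot resonate with a nonlinear hyperbolic map. Several ideas come from other subjects. Deducing equidistribution from the absence of resonance follows \cite{HS}. Our main tool is Hochman's inverse theorem \cite{Ho}, which we apply after a linearization as in \cite{BHR}. Comparing orbits with the same future and different pasts is in the spirit of \cite{BQ, Ra}, and we measure nonlinearity with the templates of \cite{EPZ, TZ}. Passing to the scale of the grid is a familiar step in the study of round-off errors \cite{GM}.

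\bigskip

In Section \ref{sec:main} we state the main theorem. In Section \ref{sec:entropy} we give a general criterion for a random map of the line to increase entropy. In Section \ref{sec:chain} we construct a limit of the Ulam Markov chain as the mesh goes to zero. In Section \ref{sec:proof} we verify the criterion for this limit and prove the theorem. Section \ref{sec:response} contains the application to linear response and an example. Section \ref{sec:app} is an appendix with the estimates on the stable foliation.

\section{Ulam's method and the main result}\label{sec:main}
Let $T$ be a $C^\infty$ Anosov diffeomorphism of $\TT^2$, with SRB measure $\mu$ and transfer operator $\mathcal L$. For $\eta=1/N$, $N\in\mathbb N$, divide $\TT^2$ into $N^2$ half-open squares $Q_i$ of side $\eta$, which we call cells. Let $\pi_\eta$ be the operator that averages a function over each cell. Ulam's operator $\mathcal L_\eta=\pi_\eta\mathcal L\pi_\eta$ is represented by the stochastic matrix
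\[
P_{ij}=\frac{\Leb(Q_i\cap T^{-1}Q_j)}{\Leb(Q_i)}.
\]
Since $T$ is transitive, this matrix is irreducible. Thus $\mathcal L_\eta$ fixes a unique probability density $h_\eta(T)$.

The map $T$ is topologically conjugate to a hyperbolic automorphism \cite{Fra}. Let $\lambda_0$ be the modulus of the expanding eigenvalue of this automorphism. Our nonlinearity assumption is the following.
\begin{enumerate}
\item[(N)] There is a point $x$ with $T^qx=x$, $q\ge1$, and $\|DT^q|_{E^u(x)}\|\ne\lambda_0^q$.
\end{enumerate}

\begin{theorem}\label{main}
Let $T$ be a $C^\infty$ Anosov diffeomorphism of $\TT^2$ satisfying {\rm (N)}. Then for every continuous $\varphi$,
\[
\lim_{\eta\to0}\int\varphi\, h_\eta(T)\,d\Leb=\int\varphi\,d\mu .
\]
More generally, if $\eta_i\to0$ and $T_i\to T$ in the $C^3$ topology, then $h_{\eta_i}(T_i)\Leb$ converges weakly to $\mu$.
\end{theorem}

\begin{remark}
By Liv\v{s}ic's theorem and the theory of equilibrium states \cite{Bo}, (N) fails exactly when $\mu$ is the measure of maximal entropy. The condition is open, and it is dense because one can perturb the derivative at a fixed point. We make no claim when (N) fails, or in higher dimensions. The proof gives no rate of convergence.
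\end{remark}

\begin{remark}
Here is the idea. We restart the Ulam chain at time $0$ with new noise. The old and the new trajectories are shadowed by two points of the same unstable leaf, at a distance $\eta\Delta$. Since the grid is a lattice, $\Delta$ can be predicted, at a small cost in entropy, from the new noise and a coarse record of the position of the grid along the old trajectory. After about $\log(1/\eta)$ iterates the two points are a macroscopic distance apart, and lie on stable leaves $z$ and $z'$. The map $z\mapsto z'$ depends on $\Delta$ and on the common unstable leaf. Under (N), the dependence on the leaf is so rough that it adds entropy, unless the statistics are already those of $\mu$. But no entropy can be added, because the two trajectories have the same law.
\end{remark}

\section{A general framework for entropy growth}\label{sec:entropy}
We write $H$ for Shannon entropy and $I$ for mutual information, in base $2$. For a random vector $x$, we denote by $x^{[n]}$ the dyadic cube of side $2^{-\lfloor n\rfloor}$ containing it. We use Fano's inequality in the following form: if $\alpha$ takes at most $K$ values and can be guessed from $\cG$ with error probability $\theta\le1/2$, then $H(\alpha|\cG)\le \theta\log K+2\theta\log(2/\theta)$. We also use
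\begin{equation}\label{eq:info}
I(\alpha;\beta\,|\,\cG,\gamma)\le I(\alpha;\beta\,|\,\cG)+H(\gamma\,|\,\cG).
\end{equation}

\begin{theorem}[Hochman {\cite[Theorem 2.7]{Ho}}]\label{hochman}
For $\eps>0$ and $m\in\mathbb N$ there is $\delta_1>0$ such that the following holds for all large $M$. Let $x,y\in[0,1]$ be independent, and suppose that $H((x+y)^{[M]})<H(x^{[M]})+\delta_1M$. Then there are disjoint sets $A,A'\subset\{1,\dots,M\}$ with $|A\cup A'|>(1-\eps)M$ such that:
\begin{enumerate}
\item for $l\in A$, with probability greater than $1-\eps$, the law of $x^{[l+m]}$ given $x^{[l]}$ has entropy greater than $(1-\eps)m$;
\item for $l\in A'$, with probability greater than $1-\eps$, the law of $y^{[l+m]}$ given $y^{[l]}$ has entropy less than $\eps m$.
\end{enumerate}
\end{theorem}

\begin{definition}
A sequence of sets $S_l\subset\R$, $l\ge1$, is \emph{$(\sigma,m)$-thin} if $S_l$ is a union of dyadic intervals of length $2^{-l-m}$, and each dyadic interval of length $2^{-l}$ contains at most $2^{(1-\sigma)m}$ of them.
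\end{definition}

\begin{lemma}\label{linear}
Let $c,\sigma\in(0,1)$ and $m\ge8/\sigma$. There is $\delta_1>0$ such that the following holds for all large $M$. If $x,y\in[0,1)$ are independent, $H(y^{[M]})\ge cM$, and $\sum_{l=1}^M\PP(x\notin S_l)\le cM/10$ for some $(\sigma,m)$-thin sequence, then
\[
H((x+y)^{[M]})\ge H(x^{[M]})+\delta_1M .
\]
\end{lemma}
\begin{proof}
Apply Theorem \ref{hochman} with $\eps=\min\{c/10,\sigma/4\}$ and suppose that the conclusion fails. By telescoping,
\[
cM\le H(y^{[M]})\le m+\frac1m\sum_{l=1}^MH(y^{[l+m]}|y^{[l]})\le m+|A|+3\eps M .
\]
Hence $|A|\ge cM/2$ for large $M$. If the law of $x^{[l+m]}$ given $x^{[l]}$ gives mass $\theta$ to $S_l$, its entropy is at most $m+1-\theta\sigma m$. It can exceed $(1-\eps)m$ only if $\theta<1/2$. Thus $\PP(x\notin S_l)\ge(1-\eps)/2$ for $l\in A$, contrary to the assumption.
\end{proof}

The next proposition allows a nonlinear action and only approximate independence.

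\begin{proposition}\label{growth}
Let $\cF$ be a $C^1$-compact set of functions with positive derivative on an interval $K$ with integer endpoints. Let $c,\sigma\in(0,1)$ and $m\ge8/\sigma$. There is $\delta>0$ such that the following holds for all large $n$. Let $z\in K$ and $z'\in\R$ be random variables, $\cG$ a $\sigma$-algebra and $\Pi$ a finite-valued random variable. Suppose that:
\begin{enumerate}
\item $|z'-\Phi(z)|\le2^{-n}$, where $\Phi\in\cF$ is measurable with respect to $(\Pi,\cG)$;
\item $I(\Pi;z^{[n]}\,|\,\cG)\le\delta n$;
\item $H(z'^{[n]}\,|\,z^{[n]},\cG)\ge cn$;
\item $\sum_{l=1}^n\PP(z\notin S_l)\le c^2n/1000$ for some $(\sigma,m)$-thin sequence.
\end{enumerate}
Then
\[
H(z'^{[n]}\,|\,\cG)\ge H(z^{[n]}\,|\,\cG)+\delta n .
\]
\end{proposition}
\begin{proof}
Let $\delta_1$ be given by Lemma \ref{linear} for $c/4$, $\sigma$, $m$. In this proof $C$ depends only on $\cF$. Fix a large $M$. Let $F$ be a nearest point to $\Phi$ in a fixed finite $2^{-M}$-dense subset of $\cF$, for the $C^1$ norm. Adding $F$ to $\cG$ changes the entropies and the mutual information above by $O_M(1)$, so we may assume that $F$ is $\cG$-measurable. Choose $i_0$ so that derivatives of elements of $\cF$ oscillate by at most $2^{-M}$ on intervals of length $2^{-i_0}$. Let $\mathcal I=\{i_0,i_0+M,i_0+2M,\dots\}\cap[0,n-M]$.

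For $i\in\mathcal I$ let $\zeta$ be the left endpoint of $z^{[i]}$ and let $a=F'(\zeta)$. Define $x,y\in[0,1)$ and $q\in\Z$ by
\[
z=\zeta+2^{-i}x,\qquad \Phi(\zeta)=a2^{-i}(q+y).
\]
By (1), $z'=a2^{-i}(q+x+y+O(2^{-M}))$. Let $\cG_i$ be generated by $\cG$, $\zeta$ and $q$. Given $\cG$ and $\zeta$, each of $q$ and $z'^{[i]}$ determines the other up to $C$ choices. Therefore
\begin{align}
H(z'^{[i+M]}\,|\,z'^{[i]},\cG)&\ge H((x+y)^{[M]}\,|\,\cG_i)-C,\label{eq:g1}\\
H(y^{[M]}\,|\,\cG_i)&\ge H(z'^{[i+M]}\,|\,z'^{[i]},z^{[n]},\cG)-C.\label{eq:g2}
\end{align}
Put $\iota_i=I(\Pi;z^{[i+M]}\,|\,z^{[i]},\cG)$. By (2) and the chain rule, $\sum_{i\in\mathcal I}\iota_i\le\delta n+O_M(1)$. Since $q$ and $y$ are measurable with respect to $(\Pi,\zeta,\cG)$,
\begin{equation}\label{eq:g3}
H(x^{[M]}|\cG_i)\ge H(z^{[i+M]}|z^{[i]},\cG)-\iota_i,\qquad I(x^{[M]};y^{[M]}|\cG_i)\le\iota_i .
\end{equation}

Choose $i\in\mathcal I$ uniformly at random and consider the conditional laws of $x$ and $y$ given $\cG_i$. Let $\tilde x,\tilde y$ be independent variables with these laws. By \eqref{eq:g2} and (3), the mean of $H(\tilde y^{[M]})$ is at least $cM/2$ when $M$ and then $n$ are large. So $H(\tilde y^{[M]})\ge cM/4$ with probability at least $c/4$. The sets $2^i(S_{i+l}-\zeta)$ form a thin sequence. By (4) and Markov's inequality, $\tilde x$ satisfies the hypothesis of Lemma \ref{linear} for these sets, with $c/4$ in place of $c$, except with probability $c/8$. Thus the lemma applies with probability at least $c/8$. In all cases $H((\tilde x+\tilde y)^{[M]})\ge H(\tilde x^{[M]})-1$.

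The pair $(x^{[M]},y^{[M]})$ takes $4^M$ values. By \eqref{eq:g3}, its mean conditional mutual information is at most $2M\delta$ for large $n$. Take $\delta$ small in terms of $M$. By Pinsker's inequality and the continuity of entropy on a finite set, replacing $(\tilde x,\tilde y)$ by $(x,y)$ then changes the mean entropy of the sum, at scale $2^{-M}$, by at most $C$. We obtain
\[
\sum_{i\in\mathcal I}H((x+y)^{[M]}|\cG_i)\ge\sum_{i\in\mathcal I}\Big(H(x^{[M]}|\cG_i)+\frac{c\delta_1M}{8}-C\Big).
\]
With \eqref{eq:g1} and \eqref{eq:g3} this gives
\[
H(z'^{[n]}|\cG)\ge H(z^{[n]}|\cG)+\Big(\frac{c\delta_1}{8}-\frac CM-\delta\Big)n-O_M(1).
\]
It suffices to choose $M$ with $C/M\le c\delta_1/32$, and then $\delta\le c\delta_1/32$ small enough.
\end{proof}

\section{Anosov maps and the Ulam chain}\label{sec:chain}
From now on $T$ satisfies the assumptions of Theorem \ref{main}. We also write $T$ for a lift to $\R^2$. The constants $C$ and $\lambda>1$ do not depend on $\eta$.

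\subsection{Basic properties of the map}
We use bounded distortion along stable and unstable leaves, and the shadowing lemma with a linear bound on the shadowing distance \cite{KH}. Let $e$ be a continuous unit vector field spanning $E^u$, and define $J$ by $DT\,e(x)=J(x)e(Tx)$. We also need the following standard facts.
\begin{enumerate}
\item[(P1)] The stable and unstable foliations are $C^{1+\alpha}$ for some $\alpha\in(0,1)$ \cite{Ha}, and their lifts form a global product \cite{Fra}. Thus there are coordinates $(z,p)$ on $\R^2$, locally of class $C^{1+\alpha}$, with $z$ constant on stable leaves and $p$ constant on unstable leaves. In these coordinates $T$ and the integer translations are product maps.
\item[(P2)] Each nonzero $v\in E^u(x)$ determines an affine parametrization $\gamma_v:\R\to W^u(x)$ with $\gamma_v(0)=x$, $\gamma_v'(0)=v$ and
\[
T\circ\gamma_v=\gamma_{DTv},\qquad\gamma_{av}(u)=\gamma_v(au),\qquad\gamma_{\gamma_v'(a)}(u)=\gamma_v(a+u);
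\]
see \cite{KK}. On bounded intervals $\gamma_v$ is smooth, and depends on $v$ continuously in every $C^r$ norm and H\"older continuously in the $C^0$ norm.
\item[(P3)] Let $\varphi$ be smooth, $\int\varphi\,d\mu=0$, and $A_j\varphi=\frac1j\sum_{i<j}\varphi\circ T^i$. For $a>0$, the set $\{|A_j\varphi|>a\}$ meets unstable segments of bounded length in sets whose length is exponentially small in $j$, uniformly in the segment. This follows from the same estimate for $\Leb$ \cite{Y} by thickening along stable leaves.
\end{enumerate}
The field $e$ and the curves $\gamma_v$, in the local $C^1$ topology, vary continuously with $T$ in the $C^3$ topology. The constants in distortion and shadowing are locally uniform.

We call $E\subset\R$ \emph{$c$-porous at scales $[\rho_1,\rho_0]$} if every interval of length $\rho\in[\rho_1,\rho_0]$ contains an interval of length $c\rho$ disjoint from $E$. Assumption (N) is used only in the next lemma, which is proved in Section \ref{sec:app}. We write $p(v)$ for the $p$-coordinate of the base point of $v$.

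\begin{lemma}\label{rough}
For every $R>1$ there are $c,\theta>0$ with the following property. Let $v,v^\circ$ be unstable vectors based in $[0,1]^2$, with norms in $[1,R]$, such that $\eps=|p(v)-p(v^\circ)|\in(0,c)$. Then the set
\[
E(v,v^\circ)=\{u\in[-R,R]:\ |z(\gamma_v(u))-z(\gamma_{v^\circ}(u))|\le\eps^2\}
\]
is $c$-porous at scales $[\eps^{2\theta},\eps^{\theta}]$.
\end{lemma}

\subsection{The limit process}
Let $T_i$ and $\eta_i$ be as in Theorem \ref{main}. After passing to a subsequence, $h_{\eta_i}(T_i)\Leb$ converges to a measure $\mu_\infty$. We have to prove that $\mu_\infty=\mu$. In the following construction we drop the index $i$.

The Ulam chain moves from $X_t$ to a uniformly distributed point $X_{t+1}$ of the cell containing $T(X_t)$. Let $(X_t)_{t\in\Z}$ be its stationary version, so that $X_0$ has density $h_\eta$. It is shadowed within $C\eta$ by a unique orbit $Y_t=T^tY_0$. The law of $Y_0$ is invariant and also converges to $\mu_\infty$. Let $\eta b_t$ be the vector from $Y_t$ to the lower left corner of the cell of $X_t$. Thus $b_t$ is bounded, and it records the position of the grid near $Y_t$.

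Next we record where a displacement of size $\eta$ becomes macroscopic. Let $\tau_t$ be the least $\tau\ge0$ with $|DT^\tau e(Y_t)|\ge1/\eta$. Let $Z_t\in[0,1]^2$ be a lift of $Y_{t+\tau_t}$, chosen by a fixed rule, and let
\[
v_t=\eta\,DT^{\tau_t}e(Y_t)\in E^u(Z_t),\qquad j_t=1+\tau_{t+1}-\tau_t .
\]
By uniform expansion, $1\le|v_t|\le C$ and $|j_t|\le C$. For suitable bounded $d_t\in\Z^2$,
\begin{equation}\label{eq:rel}
\begin{gathered}
Y_{t+1}=TY_t,\qquad Z_{t+1}=T^{j_t}Z_t-d_t,\qquad v_{t+1}=\frac{DT^{j_t}v_t}{J(Y_t)},\\
j_t+\dots+j_{t+k-1}\ge k/C-C\quad(k\ge0).
\end{gathered}
\end{equation}
The sequence $\omega=(Y_t,b_t,Z_t,v_t,j_t,d_t)_{t\in\Z}$ is stationary and takes values in a compact space.

Now we restart the chain. Let $\xi=(\xi_t)_{t\ge0}$ be independent uniform points of $[0,1)^2$, independent of $(X_t)$. Put $X_t^*=X_t$ for $t<0$. For $t\ge0$, let $X^*_t$ be the point with relative position $\xi_t$ in the cell containing $T(X^*_{t-1})$. Then $(X^*_t)$ has the same law as $(X_t)$, and it defines a sequence $\omega^*$. The two shadowing orbits are within $C\eta$ of each other at all negative times. Hence
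\[
Y_0^*=\gamma_{e(Y_0)}(\eta\Delta)\quad\text{with }|\Delta|\le C .
\]
Finally, for $t\ge0$ let $s_t\in\Z^2$ be a shortest vector such that translation by $\eta s_t$ takes the cell of $X_t$ to that of $X^*_t$. For fixed $t$, it is bounded independently of $\eta$.

Passing to a further subsequence, we assume that $(\omega,\omega^*,\xi,(s_t),\Delta)$ converges in law. From now on these letters denote the limit and $T$ is the limiting map. We write $Y$ for $(Y_t)_{t\in\Z}$, and we put $A_t=DT(Y_t)$ and $w_t=DT^te(Y_0)$.

\begin{proposition}\label{limit}
The limit has the following properties.
\begin{enumerate}
\item $\omega$ is stationary and satisfies \eqref{eq:rel}. The sequence $\omega^*$ has the same law as $\omega$, and $Y^*=Y$. The $\xi_t$ are independent, uniform, and independent of $\omega$.
\item Almost surely $s_0=0$ and, for $t\ge0$,
\[
s_{t+1}=\lfloor A_t(b_t+s_t+\xi_t)-b_{t+1}\rfloor,\qquad b^*_t=b_t+s_t-\Delta w_t,
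\]
where the integer part is taken in each coordinate.
\item $Z_0^*=T^j(\gamma_{v_0}(\Delta))-d$ for some $j\in\Z$ and $d\in\Z^2$ with $|j|,|d|\le C$.
\item $\mu_\infty$ is $T$-invariant. The law $\nu$ of $Z_0$ on $\TT^2$ satisfies $\nu\le C\mu_\infty$ and $\mu_\infty\le\sum_{|j|\le C}T^j_*\nu$.
\end{enumerate}
\end{proposition}
\begin{proof}
Item (1) is preserved by weak limits. Before the limit, for fixed $t$, we have $X^*_t-Y_t=\eta(b_t+s_t+\xi_t)$ and $Y^*_t-Y_t=\eta\Delta w_t+o(\eta)$. The second relation gives the formula for $b_t^*$. The first one and Taylor's formula give, in the limit,
\[
A_t(b_t+s_t+\xi_t)-b_{t+1}\in s_{t+1}+[0,1]^2 .
\]
Since $\xi_t$ is uniform and independent of $\omega$, almost surely none of the points $A_t(b_t+s+\xi_t)-b_{t+1}$, $s\in\Z^2$, has an integer coordinate. This proves (2).

Before the limit, $T^{\tau_0}Y^*_0=\gamma_{v_0}(\Delta)$ on the torus by (P2), and $|\tau_0^*-\tau_0|\le C$ by bounded distortion. So (3) holds, and it is a closed condition. Finally, by stationarity, for a Borel set $B$,
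\[
\PP(Y_{\tau_0}\in B)=\mathbb E\big[1_B(Y_0)\,\#\{t:t+\tau_t=0\}\big].
\]
The map $t\mapsto t+\tau_t$ is at most $C$-to-one and its image has gaps of length at most $C$. The displayed identity, together with the same identity for $Y_{\tau_0+j}$, gives both inequalities in (4) before the limit. They pass to the limit, as does invariance.
\end{proof}

\subsection{The distribution of $\Delta$}
Let $\ell_t$ be the linear form with kernel $E^s(Y_t)$ and $\ell_t(w_t)=1$. Then $\ell_{t+1}A_t=\ell_t$, and $\|\ell_t\|$ is comparable to $1/|w_t|$. Since $b_t$ and $b_t^*$ are bounded,
\begin{equation}\label{eq:delta}
|\Delta-\ell_t(s_t)|\le C/|w_t| .
\end{equation}
In particular $\Delta$ is a function of $\omega$ and $\xi$.

\begin{lemma}\label{steer}
For every $c>0$ there are $\beta,C>0$ such that, for almost every $\omega$ and every Borel set $E$ that is $c$-porous at scales $[\rho_1,\rho_0]\subset(0,1]$,
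\[
\PP(\Delta\in E\,|\,\omega)\le C(\rho_1/\rho_0)^\beta .
\]
In particular, every interval of length $\rho$ has conditional probability at most $C\rho^\beta$.
\end{lemma}
\begin{proof}
Fix $\omega$ and put $x_t=b_t+s_t+\xi_t$. Given $\xi_0,\dots,\xi_t$, the point $x_{t+1}$ is uniform in a unit square containing $A_tx_t$. Thus $\kappa_{t+1}=x_{t+1}-A_tx_t$ is bounded, and for $\eps\le1$ the conditional probability that $|\kappa_{t+1}|\le\eps$ is at least $\eps^2/2$. By \eqref{eq:delta},
\[
\Delta=\ell_t(x_t)+\sum_{i>t}\ell_i(\kappa_i).
\]
Condition on $\xi_0,\dots,\xi_{t-1}$. Then $\ell_t(x_t)$ is the image of the uniform measure on a square. Let $I_t$ be the middle half of its range. The length $|I_t|$ is determined by $\omega$ and is comparable to $1/|w_t|$, and the density on $I_t$ is at least $1/(C|I_t|)$.

Suppose that $|I_t|\in[\rho_1,\rho_0]$, and let $I'\subset I_t$ be an interval of length $c|I_t|$ disjoint from $E$. Consider the event that $\ell_t(x_t)$ lies in the middle third of $I'$ and $|\kappa_i|\le\eps$ for $t<i<t+q$. On this event
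\[
|\Delta-\ell_t(x_t)|\le C(\eps+\lambda^{-q})|I_t|.
\]
So $\Delta\in I'$, provided $\eps$ and $q$ are chosen suitably in terms of $c$. The event is determined by $\xi_0,\dots,\xi_{t+q-1}$, and its conditional probability is bounded below in terms of $c$ only. We can repeat this at $\log(\rho_0/\rho_1)/C-C$ times that are $q$ apart, which proves the first assertion. An interval of length $\rho$ is $\frac13$-porous at scales $[3\rho,1]$, which gives the second.
\end{proof}

\section{Proof of the convergence theorem}\label{sec:proof}
Suppose that $\mu_\infty\ne\mu$. Choose a smooth $\varphi$ with $\int\varphi\,d\mu=0\ne\int\varphi\,d\mu_\infty$. Let $B$ be the set of points whose backward Birkhoff averages of $\varphi$ converge to a limit of modulus greater than $3a$. For some $a>0$ we have $\mu_\infty(B)>0$. The set $B$ is invariant and is a union of unstable leaves. By Items (3) and (4) of Proposition \ref{limit}, the event $\{Z_0\in B\}$ has positive probability, is shift invariant, and coincides with $\{Z^*_0\in B\}$.

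For the rest of this section we condition on this event. Items (1)--(3) of Proposition \ref{limit} and Lemma \ref{steer} remain valid, and now $\nu\le C\mu_\infty|_B$. Constants may depend on $\varphi$ and $B$. We put
\[
z=z(Z_0),\qquad p=p(Z_0),\qquad z'=z(\gamma_{v_0}(\Delta)),\qquad z^*=z(Z_0^*).
\]
By Item (3) and (P1), $z'$ and $z^*$ are related by one of finitely many $C^1$ diffeomorphisms. So each of $z'^{[n]}$ and $z^{*[n]}$ determines the other up to $C$ choices.

Choose $C_1$ so that, for $k=k(n)=\lceil C_1n\rceil$ and large $n$, the following two statements hold.
\begin{itemize}
\item The symbols $(j_t,d_t)_{0\le t<k}$ determine $z$ within $2^{-n}$. This is possible by \eqref{eq:rel} and uniform expansion.
\item $\hat\Delta=\ell_k(s_k)$ satisfies $|\hat\Delta-\Delta|\le2^{-2n}$. This is possible by \eqref{eq:delta}.
\end{itemize}

By a \emph{net} we mean a partition $\cQ$ of $\R^2$ by a square lattice whose lines have measure zero for the law of $b_0$. There are nets of arbitrarily small mesh. Let $\bar b_t$ be the lower left corner of the square of $\cQ$ containing $b_t$, and write $\bar b_{[0,k]}=(\bar b_0,\dots,\bar b_k)$. We define
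\[
E_n(\cQ)=H(z^{[n]}\,|\,Y,\bar b_{[0,k]}),\qquad \mathsf e(\cQ)=\limsup_{n\to\infty}\frac{E_n(\cQ)}n\in[0,1].
\]
We will show that $\mathsf e$ can always be decreased by a fixed amount, by passing to another net. To do so we apply Proposition \ref{growth} with the $\sigma$-algebra $\cG$, where
\[
\cG^0=\sigma(Y,\bar b_{[0,k]},\xi),\qquad\cG=\sigma(\cG^0,s_{[0,k]}).
\]
Terms $o(n)$ and thresholds on $n$ may depend on the nets, but the other constants do not.

\subsection{Estimating the information carried by the unstable leaf}
Let $\hat v_t$ be the velocity of $\gamma_{v_t}$ at the point where it crosses the stable leaf $\{z=0\}$. Together with its base point, it lies in a bounded subset of $\R^4$. It records the unstable leaf of $Z_t$ and the speed of its parametrization, but not the position of $Z_t$ on the leaf. The first item below is a form of the principle that nonexpanding directions produce no entropy; compare \cite{LY}.

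\begin{lemma}\label{past}
We have:
\begin{enumerate}
\item $I(\hat v_0^{[l]};z^{[n]},\bar b_{[0,k]}\,|\,Y)=o(n)$, uniformly in $l$;
\item there is $\beta_1\in(0,1)$ such that $H(p^{[n]}\,|\,Y)\ge\beta_1n$ for all large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The process $\Omega_t=(j_t,d_t,\bar b_t)$ is stationary and finite-valued, and $\sigma(Y)$ is shift invariant. So $H_t=H(\Omega_{[0,t)}|Y)$ is subadditive, and $H_t/t$ has a limit $\mathsf h$.

We claim that, given $Y$ and $\Omega_{[0,t)}$, the vector $\hat v_t$ is a uniformly continuous function of $\hat v_0$, with a modulus independent of $t\ge0$. Indeed, the symbols determine a map $g$ with $Z_t=g(Z_0)$, which is $T^j$ followed by an integer translation, with $j\ge-C$. By \eqref{eq:rel} and (P2),
\[
\hat v_t=\frac{Dg\,\tilde v}{J(Y_0)\cdots J(Y_{t-1})},
\]
where $\tilde v$ is the velocity of $\gamma_{\hat v_0}$ where it crosses the stable leaf $g^{-1}\{z=0\}$. The crossing occurs at a bounded parameter. Two nearby values of $\hat v_0$ therefore give two nearby vectors $\tilde v$ based on one stable leaf. By the distortion estimate along stable leaves, their images have nearby base points and a ratio of lengths close to $1$. Since $\hat v_t$ is bounded, the claim follows.

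Thus for each $l$ there is $l'$ such that $\hat v_0^{[l']}$, $Y$ and $\Omega_{[0,t)}$ determine $\hat v_t^{[l]}$ up to $C$ choices, for every $t\ge0$. Splitting $[0,Lt)$ into $L$ blocks and using stationarity,
\[
H_{Lt}\le H(\hat v_0^{[l']})+L\big(H(\Omega_{[0,t)}\,|\,\hat v_0^{[l]},Y)+C\big).
\]
Divide by $L$ and let $L\to\infty$. We get $I(\hat v_0^{[l]};\Omega_{[0,t)}|Y)\le H_t-t\mathsf h+C=o(t)$. Since $\Omega_{[0,k]}$ determines $z^{[n]}$ up to $C$ choices, (1) follows.

For (2), Lemma \ref{steer} and the equality of the laws of $\omega$ and $\omega^*$ give
\[
H(z^{[n]}|Y)=H(z^{*[n]}|Y)\ge H(z'^{[n]}|\omega)-C\ge\beta n-C .
\]
By stationarity the same bound holds for $z_-=z(Z_{-k})$. Let $n'=C_2n$, with $C_2$ a large integer. Then $z^{[n']}$, $p^{[n']}$ and the integer $j_{-k}+\dots+j_{-1}$ determine $z_-^{[n]}$ up to $C$ choices. That integer takes at most $Cn$ values. Moreover, with $k'=k(n')$,
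\[
I(z_-^{[n]};z^{[n']}|Y)\le I(\Omega_{[-k,0)};\Omega_{[0,k')}|Y)+C=H_k+H_{k'}-H_{k+k'}+C=o(n).
\]
Hence $\beta n\le H(p^{[C_2n]}|Y)+o(n)$, which proves (2).
\end{proof}

\subsection{Estimating $H(z'^{[n]}|\cG)$ from above}
The next lemma is where we use that the cells are translates of each other by a lattice.

\begin{lemma}\label{cost}
For every net $\cQ_0$ and every $\eps>0$ there is a net $\cQ$ such that, for large $n$, the $\sigma$-algebras defined by $\cQ$ satisfy
\[
H(s_{[0,k]}\,|\,\cG^0)\le\eps n,\qquad H(z'^{[n]}\,|\,\cG)\le E_n(\cQ_0)+\eps n .
\]
\end{lemma}
\begin{proof}
Let $\varrho$ be the mesh of $\cQ$. Given $\cG^0$ and $s_t$, we guess that $s_{t+1}$ equals
\[
\lfloor A_t(\bar b_t+s_t+\xi_t)-\bar b_{t+1}\rfloor .
\]
By Item (2) of Proposition \ref{limit}, the guess is wrong only if $A_t(b_t+s_t+\xi_t)-b_{t+1}$ has a coordinate within $C\varrho$ of an integer. Since $\xi_t$ is independent of $\omega$ and $s_t$, this has probability at most $C\varrho$. For small $\varrho$ the error lies in $\{-1,0,1\}^2$. Fano's inequality and the chain rule give the first bound when $\varrho$ is small.

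Let $\beta^*_t$ be the square of $\cQ_0$ containing $b^*_t$. For $0\le t\le k$, the vector $\bar b_t+s_t-\hat\Delta w_t$ is $\cG$-measurable. By \eqref{eq:delta}, it is within $C(\varrho+\lambda^{t-k})$ of $b_t^*$. So it identifies $\beta^*_t$ unless $b^*_t$ is within this distance of a line of $\cQ_0$. Now $b^*_t$ has the law of $b_0$, which gives these lines measure zero. Taking $\varrho$ small and using Fano's inequality again, we get $H(\beta^*_{[0,k]}|\cG)\le\eps n/2$ for large $n$. Therefore
\[
H(z'^{[n]}|\cG)\le C+\frac{\eps n}2+H(z^{*[n]}\,|\,Y,\beta^*_{[0,k]}).
\]
The last term equals $E_n(\cQ_0)$, because $\omega^*$ has the law of $\omega$ and $Y^*=Y$.
\end{proof}

\subsection{Estimating $H(z'^{[n]}|z^{[n]},\cG)$ from below}
\begin{lemma}\label{drift}
There are $c_0,\eps_0\in(0,1)$ with the following property. If a net satisfies $H(s_{[0,k]}|\cG^0)\le\eps_0n$ for large $n$, then $H(z'^{[n]}\,|\,z^{[n]},\cG)\ge c_0n$ for large $n$.
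\end{lemma}
\begin{proof}
We show that a bounded number of restarts reveal the coordinate $p$. Take $L$ independent copies of $\xi$, independent of $\omega$. They define $\Delta_i$, $\hat\Delta_i$, $z_i'$ and $\sigma$-algebras $\cG_{(i)}$, for $1\le i\le L$. Let $\mathcal H$ be generated by $z^{[n]}$ and all the $\cG_{(i)}$. The vector $\hat v_0$ determines $p$. By Lemma \ref{past}, the independence of the noises from $\omega$, and the hypothesis,
\begin{equation}\label{eq:d1}
H(p^{[n/3]}\,|\,\mathcal H)\ge\beta_1n/3-L\eps_0n-o(n).
\end{equation}

Let $R$ be larger than the bounds on $|v_0|$ and $|\Delta|+1$. By (P2) there is a set $\mathcal N$ of at most $2^{Cn}$ unstable vectors, based in $[0,1]^2$ and with norms in $[1,R]$, with the following property. For each possible $v_0$, some $v^\circ\in\mathcal N$ satisfies $|p(v^\circ)-p|\le2^{-n}$ and $|z\circ\gamma_{v^\circ}-z\circ\gamma_{v_0}|\le2^{-n}$ on $[-R,R]$.

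Put $\kappa=\beta_1/9$. Call $v^\circ\in\mathcal N$ compatible if $p(v^\circ)$ is within $2^{-n}$ of the interval $p^{[\kappa n]}$ and, for each $i$, the number $z(\gamma_{v^\circ}(\hat\Delta_i))$ is within $2^{1-n}$ of the interval $z_i'^{[n]}$. For large $n$ a compatible vector exists. Suppose that a compatible vector has $|p(v^\circ)-p|\ge2^{-n/3}$. Then $|p(v^\circ)-p|\le C2^{-\kappa n}$, and all the $\Delta_i$ belong to the set $E(v_0,v^\circ)$ of Lemma \ref{rough}. Given $\omega$, the $\Delta_i$ are independent. By Lemmas \ref{rough} and \ref{steer}, the probability that such a vector exists is at most
\[
2^{Cn}\big(C2^{-\beta\theta\kappa n}\big)^L .
\]
Fix $L$ so large that this tends to $0$. Then any compatible vector locates $p$ within $2^{-n/3}$, with probability tending to $1$. By Fano's inequality,
\[
H\big(p^{[n/3]}\,\big|\,\mathcal H,p^{[\kappa n]},z_1'^{[n]},\dots,z_L'^{[n]}\big)=o(n).
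\]
Consequently
\[
H(p^{[n/3]}|\mathcal H)\le\kappa n+L\,H(z'^{[n]}|z^{[n]},\cG)+o(n).
\]
Comparing with \eqref{eq:d1} proves the lemma, with $c_0=\beta_1/(9L)$ and $\eps_0=\beta_1/(10L)$.
\end{proof}

\subsection{Constructing the thin sets}
\begin{lemma}\label{thin}
There are $\sigma\in(0,1)$, $m\ge8/\sigma$ and a $(\sigma,m)$-thin sequence such that $\sum_{l=1}^n\PP(z\notin S_l)\le c_0^2n/1000$ for large $n$.
\end{lemma}
\begin{proof}
We use the coordinates $(z,p)$, and consider only dyadic intervals that meet the bounded range of $z$. For such an interval $D$ of length $2^{-l}$, let $t(D)$ be the first time at which the image of the unstable segment $D\times\{0\}$ has length at least $1$. Let $j=\lfloor m/C_3\rfloor$. Define $S_l\cap D$ as the union of the dyadic intervals of length $2^{-l-m}$ that contain a point $\zeta$ with
\[
|A_j\varphi(T^{t(D)}(\zeta,0))|>2a .
\]
By bounded distortion, the image of such an interval at time $t(D)$ has length comparable to $2^{-m}$. If $C_3$ is large, its length stays below $C2^{-m/2}$ for $j$ more steps. So, for large $m$, we have $|A_j\varphi|>a$ on the whole image. By (P3), the sequence is $(\sigma,m)$-thin for some $\sigma>0$ and all large $m$.

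The orbits of $Z_0$ and $(z,0)$ are forward asymptotic, at a uniform rate. Thus, for large $l$, the relation $z\notin S_l$ implies $|A_j\varphi(T^tZ_0)|\le3a$ at $t=t(z^{[l]})$. The map $l\mapsto t(z^{[l]})$ is at most $C$-to-one and is bounded by $Cl$. Since $\nu\le C\mu_\infty|_B$ and the latter measure is invariant,
\[
\sum_{l=1}^n\PP(z\notin S_l)\le C+Cn\,\mu_\infty\big(B\cap\{|A_j\varphi|\le3a\}\big).
\]
Forward and backward Birkhoff averages have the same limit $\mu_\infty$-almost everywhere. By the definition of $B$, the last measure tends to $0$ as $j\to\infty$. It suffices to take $m$ large.
\end{proof}

\subsection{End of the proof}
For an unstable vector $v$ based on $\{z=0\}$, the map $G_v=z\circ\gamma_v$ is a $C^1$ diffeomorphism of $\R$. Put
\[
\Phi_{v,u}(\zeta)=G_v(G_v^{-1}(\zeta)+u).
\]
By (P2), $z'=\Phi_{\hat v_0,\Delta}(z)$. Let $v$ range over a compact set of nonzero vectors containing all values of $\hat v_0$, let $|u|\le R$, and restrict the maps to an interval with integer endpoints containing the range of $z$. We obtain a $C^1$-compact family $\cF$. Let $\delta$ be given by Proposition \ref{growth} for $\cF$, $c_0$, $\sigma$ and $m$. None of these depends on a net. Put $\eps=\min\{\eps_0,\delta/4\}$.

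Let $\cQ_0$ be any net and let $\cQ$ be given by Lemma \ref{cost}. For each $n$ take $\Pi=\hat v_0^{[l]}$ and $\Phi=\Phi_{v,\hat\Delta}$, where $v$ is a fixed possible value of $\hat v_0$ in the cube $\Pi$. Assumption (1) of Proposition \ref{growth} holds if $l$ is large enough in terms of $n$. By \eqref{eq:info}, the independence of $\xi$ from $\omega$, and Lemmas \ref{past} and \ref{cost},
\[
I(\Pi;z^{[n]}|\cG)\le I(\Pi;z^{[n]}|Y,\bar b_{[0,k]})+\eps n\le\eps n+o(n).
\]
So assumption (2) holds for large $n$. Assumptions (3) and (4) are Lemmas \ref{drift} and \ref{thin}. Moreover $H(z^{[n]}|\cG)\ge H(z^{[n]}|\cG^0)-\eps n=E_n(\cQ)-\eps n$. The proposition and Lemma \ref{cost} now give, for large $n$,
\[
E_n(\cQ)-\eps n+\delta n\le H(z'^{[n]}|\cG)\le E_n(\cQ_0)+\eps n .
\]
Hence $\mathsf e(\cQ)\le\mathsf e(\cQ_0)-\delta/2$. Since $\cQ_0$ was arbitrary and $0\le\mathsf e\le1$, iterating this inequality gives a contradiction. Therefore $\mu_\infty=\mu$, and Theorem \ref{main} is proved.\qed

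\section{Linear response for deterministic perturbations}\label{sec:response}
Let $T_\eps$ be a smooth family of diffeomorphisms with $T_0=T$, and let $\mu_\eps$ be the SRB measure of $T_\eps$. Put $X=\partial_\eps T_\eps|_{\eps=0}\circ T^{-1}$. By Ruelle's theorem \cite{R}, for smooth $\varphi$,
\begin{equation}\label{eq:ruelle}
\frac d{d\eps}\int\varphi\,d\mu_\eps\Big|_{\eps=0}=\sum_{n\ge0}\int D(\varphi\circ T^n)X\,d\mu .
\end{equation}

\begin{corollary}\label{response}
Suppose that $T$ satisfies {\rm (N)} and $\varphi$ is smooth. There is a positive function $\eps_*(\eta)$, tending to $0$ with $\eta$, such that
\[
\int\varphi\,\frac{h_\eta(T_\eps)-h_\eta(T)}\eps\,d\Leb
\]
converges to the response \eqref{eq:ruelle} when $\eta\to0$ and $\eps\to0$ with $|\eps|\ge\eps_*(\eta)$.
\end{corollary}
\begin{proof}
Choose $\eps_1>0$ so that $T_\eps$ is Anosov and satisfies (N) for $|\eps|\le\eps_1$. Let
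\[
r(\eta)=\sup_{|\eps|\le\eps_1}\Big|\int\varphi\,h_\eta(T_\eps)\,d\Leb-\int\varphi\,d\mu_\eps\Big| .
\]
By compactness, the continuity of $\eps\mapsto\mu_\eps$, and the second assertion of Theorem \ref{main}, $r(\eta)\to0$. The computed quotient differs from the exact one by at most $2r(\eta)/|\eps|$. Take $\eps_*(\eta)=\sqrt{r(\eta)+\eta}$.
\end{proof}

Unlike the bounds of \cite{BGNN} for expanding maps, the function $\eps_*$ is not explicit.

\subsection{An example}
For $|\kappa|<1$ consider
\[
T(x_1,x_2)=\Big(2x_1+x_2+\frac\kappa{2\pi}\sin(2\pi x_1),\ x_1+x_2\Big)\mod 1 .
\]
The derivative preserves the cone $\{u_1u_2\ge0\}$, and its inverse preserves the cone $\{u_1u_2\le0\}$. In both cases the $\ell^1$ norm is uniformly expanded, so $T$ is an Anosov diffeomorphism. For $\kappa\ne0$ it does not preserve $\Leb$. The unstable eigenvalue at the origin is
\[
\tfrac12\Big(3+\kappa+\sqrt{(1+\kappa)^2+4}\Big),
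\]
which equals $\lambda_0$ only for $\kappa=0$. Thus Theorem \ref{main} and Corollary \ref{response} apply for every $\kappa$ with $0<|\kappa|<1$.

\section{Appendix: estimates on the stable foliation}\label{sec:app}
\subsection{The stable direction along an unstable leaf}
Let $v\in E^u(x)$ be a unit vector and write $\gamma=\gamma_v$. The function
\[
D_v(u)=\prod_{i\ge1}\frac{\det DT(T^{-i}\gamma(u))}{\det DT(T^{-i}x)}
\]
is positive and smooth, with bounds on compact intervals that are uniform in $v$. Let $V_v(u)\in E^s(\gamma(u))$ be defined by $\det(\gamma'(u),V_v(u))=D_v(u)$. The component of $V_v$ orthogonal to $\gamma'$ is smooth. We write the other component as $\Theta_v\gamma'$, so that
\[
\Theta_v=\langle V_v,\gamma'\rangle/|\gamma'|^2 .
\]
This function is continuous in $(v,u)$, and it is a template in the sense of \cite{EPZ, TZ}. Replacing $v$ by the unit tangent vector at another point of the leaf changes $\Theta_v$ by an affine change of variable and a constant factor.

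Let $v_n=DT^nv/|DT^nv|$ and $J_{i,n}=|DT^{n-i}v_i|$. In this section $v_n$ has this meaning only. From the definitions,
\[
DT\,V_v(u/J_{0,1})=\frac{\det DT(x)}{J_{0,1}}\,V_{v_1}(u).
\]
Taking tangential components gives
\[
\Theta_{v_1}(u)=\chi_v\,\Theta_v(u/J_{0,1})+g_v(u),\qquad\chi_v=J_{0,1}^2/\det DT(x),
\]
where $g_v$ is smooth with uniform bounds. Put $\chi_{i,n}=\chi_{v_i}\cdots\chi_{v_{n-1}}$. By iteration,
\begin{equation}\label{eq:template}
\Theta_{v_n}(u)=\chi_{0,n}\Theta_v(u/J_{0,n})+\sum_{i=1}^n\chi_{i,n}\,g_{v_{i-1}}(u/J_{i,n}).
\end{equation}
Since $J_{i,n}\ge\lambda^{n-i}/C$, there is an integer $K\ge5$ with $|\chi_{i,n}|\le CJ_{i,n}^K$. Thus each derivative of order greater than $K$ of the sum in \eqref{eq:template} is bounded on $[-1,1]$, uniformly in $v$ and $n$.

\begin{lemma}\label{template}
Assume {\rm (N)} and let $r>K$ be an integer. There is $c>0$ such that, for every unit $v\in E^u$, every $\rho\in(0,1]$ and every polynomial $P$ of degree less than $r$, the interval $[-\rho,\rho]$ contains an interval of length $c\rho$ on which $|\Theta_v-P|\ge c\rho^K$.
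\end{lemma}
\begin{proof}
Suppose not. Then for arbitrarily small $c$ there are $v$, $\rho$ and $P$ such that $\{|\Theta_v-P|<c\rho^K\}$ meets every subinterval of $[-\rho,\rho]$ of length $c\rho$. Let $n\ge0$ be least with $J_{0,n}\rho\ge1$, so that $|\chi_{0,n}|\rho^K\le C$. By \eqref{eq:template}, on a $Cc$-dense subset of $[-1,1]$,
\[
|\Theta_{v_n}-\tilde P-g|\le Cc .
\]
Here $\tilde P$ is a polynomial of degree less than $r$, and $g$ is the sum in \eqref{eq:template} minus its Taylor polynomial of degree $r-1$. So $g$ is bounded in $C^{r+1}$. The polynomials $\tilde P$ are bounded on these subsets, hence bounded. Letting $c\to0$ along a subsequence, we find a unit vector $w$ such that $\Theta_w$ is $C^r$ on $[-1,1]$.

Apply \eqref{eq:template} to the unit tangent vectors $v$ of the segment $\gamma_w([-\frac12,\frac12])$. For large $n$, the $r$-th derivatives of $\Theta_{v_n}$ are uniformly bounded on $[-1,1]$. The forward images of the segment are dense in $\TT^2$. By continuity, all the functions $\Theta_v$ are uniformly $C^{r-1,1}$. So $E^s$ is uniformly $C^{r-1,1}$ along unstable leaves. It is uniformly smooth along stable leaves. By Journ\'e's theorem \cite{Jo}, a function that is uniformly $C^{j,\alpha}$ along two transverse foliations with uniformly smooth leaves is $C^{j,\alpha}$. Since $r\ge6$, the bundle $E^s$ and the stable foliation are $C^4$.

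The rest is a known rigidity argument; compare \cite{Gh}. The stable foliation is topologically conjugate to a linear foliation whose slope is a quadratic irrational. Its return map to a smooth closed transversal is therefore a $C^4$ circle diffeomorphism with rotation number of bounded type. By Herman's theorem \cite{He}, it is $C^1$-conjugate to a rotation. Thus the transverse invariant measure, which is unique up to a factor, has a continuous positive density. In the linear model, the map expands this measure by the factor $\lambda_0$. It follows that $\|DT^q|_{E^u(x)}\|=\lambda_0^q$ whenever $T^qx=x$, contrary to (N).
\end{proof}

\subsection{Proof of Lemma \ref{rough}}
Put $\theta=\alpha/(4K)$ and fix an integer $r>K+2/\theta$. Let $I$ be an interval of length $\rho\in[\eps^{2\theta},\eps^\theta]$ that meets $[-R,R]$. Apply the same affine change of parameter to $\gamma_v$ and $\gamma_{v^\circ}$, so that $I$ is centred at $0$ and the first curve becomes $\gamma=\gamma_w$ with $|w|=1$. Call the second curve $\gamma^\circ$. This changes lengths by a bounded factor.

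Along $\gamma$, the coordinate field $\partial_p$ is a constant multiple of $V_w$. Indeed, $T$ and the integer translations multiply both fields by factors that are constant along an unstable leaf. So their quotient, divided by its value at $u=0$, is unchanged when we apply $T^{-n}$ and translate back to the unit square. The segment then shrinks to a point, and the normalized quotient tends to $1$. The constant multiple is bounded away from $0$ and $\infty$.

Let $u\in I$ correspond to a point of $E(v,v^\circ)$. The $p$-coordinates of $\gamma^\circ(u)$ and $\gamma(u)$ differ by $\pm\eps$, and their $z$-coordinates differ by at most $\eps^2$. By (P1),
\[
\gamma^\circ(u)-\gamma(u)=\kappa\eps V_w(u)+O(\eps^{1+\alpha}),
\]
where $\kappa$ does not depend on $u$ and $1/C\le|\kappa|\le C$. On the other hand, the function $\langle\gamma^\circ-\gamma,\gamma'\rangle/|\gamma'|^2$ is bounded in $C^r$. On $I$ it is therefore within $C\rho^r$ of a polynomial of degree less than $r$. Dividing by $\kappa\eps$, we obtain a polynomial $P$ of degree less than $r$ such that, at all these points $u$,
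\[
|\Theta_w(u)-P(u)|\le C\big(\eps^\alpha+\rho^r/\eps\big)\le C\big(\eps^{\alpha/2}+\eps\big)\rho^K .
\]
For small $\eps$, Lemma \ref{template} gives a subinterval of $I$, of length at least $\rho/C$, on which this inequality fails. That subinterval is disjoint from $E(v,v^\circ)$, as required.\qed

\end{document}
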